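\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\IZ{{\mathbb Z}}
\def\IP{{\mathbb P}}
\def\IE{{\mathbb E}}
\def\cC{{\cal C}}
\def\cF{{\cal F}}
\def\cU{{\cal U}}
\def\cV{{\cal V}}
\def\e{\varepsilon}
\def\lr{\leftrightarrow}
\def\var{{\rm var}}

\begin{document}

\begin{center}
{\bf A BOUND ON THE CRITICAL WINDOW FOR THE GIANT VACANT\\ COMPONENT OF RANDOM WALK ON A DISCRETE TORUS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the set of sites which a random walk on the discrete torus of side-length $N$ and dimension $d\ge3$ has not visited by time $uN^d$. Its giant component is known to disappear when $u$ crosses the critical level $u_*$ of random interlacements. We show that this happens within a window of width $\exp\{-c\sqrt{\log N}\}$ around $u_*$. Above the window, all components have diameter at most $N^\beta$. Below it, one component comes within distance $N^\beta$ of every site, and its density is given by the percolation function of random interlacements, up to a shift of the level by the width of the window and an error polynomially small in $N$. We also show that a component of volume $c(u_*-u)^CN^d$ exists as soon as $u_*-u\ge N^{-c}$.
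\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A random walk on a large discrete torus, run for a time proportional to the volume, leaves a positive fraction of the sites unvisited when $d\ge3$. At first these sites contain a giant component, and later they fall apart into small pieces. This article is about how quickly the first picture turns into the second.

Benjamini and Sznitman \cite{BS} constructed the giant component at time $uN^d$ for large $d$ and small $u$. They showed that it has positive density and comes within distance $N^\beta$ of every site. After the introduction of random interlacements \cite{Sz}, the problem was taken further in \cite{TW} and \cite{CT}. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{D1} then proved, for all $d\ge3$, that there is a giant component for each fixed $u<u_*$ and that all components are small for each fixed $u>u_*$. Local uniqueness for the infinite-volume model at all $u<u_*$ was obtained in \cite{GRS}. These results give no rate at which $u$ may approach $u_*$ as $N$ grows. The problem of quantifying the transition is raised in Section 1.2 of \cite{D1}, and it is the one we address.

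\medskip
Let $d\ge3$ and $E=(\IZ/N\IZ)^d$. Under $P$, let $X$ be simple random walk on $E$ with uniform starting point, and let
\begin{equation}\label{0.1}
V_N^u=E\setminus\{X_n;\ 0\le n\le uN^d\},\qquad u\ge0 .
\end{equation}
By \cite{Wi}, the restriction of $V^u_N$ to a fixed finite set converges in law to that of $\cV^u\subseteq\IZ^d$, the vacant set of random interlacements at level $u$. We write $\theta(u)$ for the probability that the origin lies in an infinite component of $\cV^u$, with $\theta=1$ on $(-\infty,0]$. One knows from \cite{Sz} and \cite{SS} that
\begin{equation}\label{0.2}
u_*=\sup\{u;\ \theta(u)>0\}\in(0,\infty).
\end{equation}

Given $\beta\in(0,1)$, we set, with a suitable $c_0(d)>0$,
\begin{equation}\label{0.3}
w_N=\exp\{-c_0\sqrt{\beta\log N}\}.
\end{equation}
Our main result is Theorem \ref{main}. It states that with probability tending to $1$ the following three properties hold for all $u\ge0$ simultaneously:
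\begin{align}
&\mbox{if $u\ge u_*+w_N$, all components of $V^u_N$ have diameter at most $N^\beta$;}\label{0.4}\\[1ex]
&\mbox{if $u\le u_*-w_N$, some component $O$ of $V_N^u$ is within distance $N^\beta$}\label{0.5}\\
&\mbox{of every site of $E$ and satisfies $|O|\ge(\theta(u+w_N)-N^{-\beta/4})N^d$;}\nonumber\\[1ex]
&\mbox{the components of $V^u_N$ of diameter larger than $N^\beta$ have total}\label{0.6}\\
&\mbox{volume at most $(\theta(u-w_N)+N^{-\beta/4})N^d$.}\nonumber
\end{align}
The window is thus narrower than any negative power of $\log N$. In Theorem \ref{RI} we show that $\theta(u)\ge c(u_*-u)^C$ for $0\le u<u_*$, so that the volume bound in (\ref{0.5}) is effective for all $u\le u_*-2w_N$. The same theorem bounds the correlation length of $\cV^u$, at distance $x$ from $u_*$, by $\exp\{C(\log x)^2\}$.

By (\ref{0.5}) and (\ref{0.6}), the components other than $O$ with diameter larger than $N^\beta$ have total density at most $\theta(u-w_N)-\theta(u+w_N)+2N^{-\beta/4}$. Since $\theta$ is monotone, for large $N$ this is at most $2\sqrt{w_N}$ for all $u$ outside a deterministic set of measure at most $2\sqrt{w_N}$. In this sense the giant component is unique.

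For the mere existence of a large component we can come polynomially close to $u_*$. We prove in Theorem \ref{poly} that, uniformly in $0\le u\le u_*-N^{-c_1}$,
\begin{equation}\label{0.7}
\lim_N P\big[V^u_N\mbox{ has a component of volume at least }c(u_*-u)^CN^d\big]=1 .
\end{equation}

One expects (\ref{0.4})--(\ref{0.6}) to hold with a negative power of $N$ in place of $w_N$, and that $\theta(u_*)=0$. We prove neither, see Remark \ref{rem}. For Bernoulli percolation, the correlation length was bounded by $\exp\{Cx^{-2}\}$ in \cite{DKT}. Continuity of the transition (see \cite{WY} and the references there) and polynomial decay of the critical one-arm probability \cite{Fe} have recently been established for that model. The inequalities behind these advances are not available for the trace of a walk.

\medskip
Let us describe the proofs. We first replace the walk by a Poisson cloud of walks of length $T$, at the price of changing $u$ by $T^{-c}$. This approximation is central to \cite{D1} and \cite{D3}. We give a short proof, based on the soft local times of \cite{PT}, which has a polynomial error and works on the whole torus. We then add rare independent bonds of length at most $2T$. By an argument in the manner of \cite{AG}, they can be traded for a small decrease of $u$. From then on, factors $T^C$ are harmless.

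The next step shows that two given sites are locally connected with probability at least $T^{-C}$, even at distances much larger than any power of $T$. The mechanism is that a long cluster of low density touches a much larger volume of other clusters. We quantify this with Pl\"unnecke's inequality for sumsets. It follows that either the model is visibly supercritical at some scale, or two separate crossings of an annulus of aspect ratio $T^C$ are unlikely at every scale.

In the second case we consider the event that a cluster winds around an auxiliary torus. The sets which carry its Fourier expansion then rarely have isolated pieces, so they branch each time the scale is divided by $T^C$. Annuli were used to control such sets in planar percolation in \cite{GPS}. After $C\log T$ scales, the threshold of the event is too sharp to be compatible with the second case. This is how the length $\exp\{C(\log T)^2\}$ arises. We do not use the results of \cite{D1}, \cite{D3} or \cite{GRS}.

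\medskip
The article is organized as follows. Section 1 compares the walk with the cloud. Section 2 introduces the extra bonds. Section 3 proves the lower bound on connection probabilities, and Section 4 draws its consequences for the uniqueness of long clusters. Section 5 contains the sharp threshold argument. The main results are proved in Section 6.

\medskip
We write $c,C$ for positive constants which depend only on $d$ and may change from line to line. Numbered constants keep their value. Distances and diameters refer to the sup-norm $|\cdot|$, and $B(x,r)$ is the corresponding closed ball. For a set $K$, $|K|$ is its cardinality.

\section{Comparison with a cloud of short walks}

In this section we show that the trace of the walk lies between two Poisson clouds of short walks with nearly equal intensities. Throughout the article $T$ is a large integer, and
\begin{equation}\label{1.1}
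\e=T^{-1/50},\qquad L=2T,\qquad R=R_T=[\exp\{A(\log T)^2\}].
\end{equation}
The constant $A\ge2$ will be fixed in the proof of Theorem \ref{sharp}. Until then constants do not depend on $A$, although the meaning of ``$T$ large'' does.

On $\IZ^d$ or on a torus, let $\nu$ give mass $(2d)^{-(T-1)}$ to each nearest neighbor path $\gamma=(\gamma(0),\dots,\gamma(T-1))$. Consider a Poisson process of pairs $(\gamma,v)$, $v\ge0$, with intensity $\nu\otimes dv$. The path $\gamma$ is {\it present at level} $u$ if there is a point $(\gamma,v)$ with $v\le u/T$. A site is {\it vacant} if it lies on no present path, and $Q^u=Q^u_T$ is the law of the set of vacant sites. We set
\begin{equation}\label{1.2}
\vartheta_T(u)=Q^u[0\lr B(0,R)^c],
\end{equation}
where the arrow refers to a vacant nearest neighbor path in $\IZ^d$.

\begin{proposition}\label{couple} $(N\ge T^2,\ 0\le u\le u_*+2)$

If $\cal A$ is an increasing event depending on the sites of $K\subseteq E$, then
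\begin{equation}\label{1.3}
Q^{u+\e}[{\cal A}]-|K|e^{-1/\e}\le P[V^u_N\in{\cal A}]\le Q^{u-\e}[{\cal A}]+|K|e^{-1/\e}.
\end{equation}
The same holds on $\IZ^d$ for finite $K$, with $\cV^u$ in place of $V_N^u$.
\end{proposition}

We need two tools. The first is the soft local time construction of \cite{PT}, Section 4.

\begin{lemma}\label{slt}
Let $(\cF_k)$ be a filtration, and let $\gamma_k$, $0\le k<n$, be $\cF_{k+1}$-measurable paths in $E$ with $P[\gamma_k=\gamma\,|\,\cF_k]=g_k(\gamma)\nu(\gamma)$. One can couple them with the Poisson process and with i.i.d.\ standard exponential variables $\xi_k$, independent of the filtration, so that the paths of the points $(\gamma,v)$ with
\[
v\le G(\gamma):=\sum_{k<n}\xi_kg_k(\gamma)
\]
are exactly $\gamma_0,\dots,\gamma_{n-1}$.
\end{lemma}

\begin{proof}
At step $k$, raise the current curve by $\xi g_k$, increasing $\xi$ until a new point is met. By lack of memory, the value $\xi_k$ reached is exponential, the path $\gamma_k$ met has law $g_k\nu$, the points above the new curve form a Poisson process, and the three are independent. Then sample the remaining $\cF_{k+1}$-measurable variables from their conditional law, using independent randomness.
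\end{proof}

The second tool is a concentration estimate. In this section $a=T^{-1/40}$ and $b=T^{-9/8}$, and $\ell\in[T/2,2T]$ is an odd integer. The eigenvalues $\lambda_k=\frac1d\sum_i\cos(2\pi k_i/N)$ of the walk satisfy $N^{-d}\sum_{|\lambda_k|<1}|\lambda_k|^j\le Cj^{-d/2}$ for $j\ge1$. As $\ell$ is odd, the eigenvalue $-1$, if present, contributes at most $N^{-d}$ to the next sum. So the transition probabilities satisfy
\begin{equation}\label{1.4}
\Big|\sum_{1\le m<j}\big(p_{m\ell}(z,y)-N^{-d}\big)\Big|\le CT^{-3/2},\qquad j\ge1,\ z,y\in E.
\end{equation}
We also recall Khas'minskii's bound. If a non-negative additive functional has increments at most $h$, and expectation at most $h$ from every starting point, then it exceeds $3jh$ with probability at most $2^{-j}$. This follows from Markov's inequality and the strong Markov property.

\begin{lemma}\label{conc}
Let $Z_m=F((X_{m\ell+i})_{0\le i\le\ell},\zeta_m)$, where $0\le F\le b$ and the $\zeta_m$ are i.i.d.\ and independent of $X$. Assume that the mean $\mu$ of $Z_0$ under $P$ is at most $N^{-d}$. Let $\xi_m$ be standard exponential variables, independent of each other and of the rest. Then for any starting point and $n\le2(u_*+3)N^d/T$, one has
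\begin{equation}\label{1.5}
\Big|\sum_{m<n}\xi_mZ_m-n\mu\Big|\le Ca/T
\end{equation}
outside an event of probability at most $2\exp\{-T^{1/20}\}$.
\end{lemma}

\begin{proof}
Write $\Sigma_j=\sum_{m<j}\xi_mZ_m$, $\lambda=a^2/b$ and $M=[aN^d/\lambda]$, and let $j\le M$. Then $\lambda j\mu\le a$. For any starting point $z$, (\ref{1.4}) gives $\lambda|\IE_z\Sigma_j-j\mu|\le C\lambda b=Ca^2$. We apply Khas'minskii's bound to $\sum_{m<j}Z_m$ with $h=Ca/\lambda$ and integrate out the $\xi_m$. This yields $\IE_z\exp\{c\lambda\Sigma_j/a\}\le C$. Expanding the exponential to second order, we find
\[
\IE_z\exp\{\pm\lambda(\Sigma_j-j\mu)\}\le1+Ca^2 .
\]
The first $n$ terms split into at most $C\lambda/(aT)$ groups of at most $M$ consecutive terms. By the Markov property, $\IE_z\exp\{\pm\lambda(\Sigma_n-n\mu)\}\le\exp\{Ca\lambda/T\}$. Since $a\lambda/T=T^{1/20}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{couple}]
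The last statement follows by letting $N\to\infty$. For each inequality in (\ref{1.3}) we construct a coupling in which a given site $x$ violates the required inclusion with probability at most $e^{-1/\e}$. Let $t=[aT]$.

\medskip
We begin by placing the cloud inside the trace. Take $\ell\in\{T+2t,T+2t+1\}$ and $n=[uN^d/\ell]$. Let $U_k$ be independent and uniform on $\{t,\dots,2t-1\}$, and let $\gamma_k=(X_{k\ell+U_k+i})_{0\le i<T}$. Given $X$ up to time $k\ell$ and the earlier $U_j$, the density of $\gamma_k$ is
\[
g_k(\gamma)=t^{-1}\sum_{t\le i<2t}p_i(X_{k\ell},\gamma(0))\le Ct^{-3/2}\le b,
\]
and it has mean $N^{-d}$. By Lemma \ref{conc}, outside an event of probability $T^C\exp\{-T^{1/20}\}$, one has $G(\gamma)\ge(u-Ca)/T\ge(u-\e)/T$ for all $\gamma$ starting in $B(x,T)$. In that case every path through $x$ which is present at level $u-\e$ is one of the $\gamma_k$. This proves the second inequality.

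\medskip
We now cover the trace by the cloud. Take $\ell\in\{T-2t-1,T-2t\}$, and extend $X$ to a stationary walk indexed by $\IZ$. Let $U_k,S_k$, $k\in\IZ$, be independent and uniform on $\{0,\dots,t-1\}$, and let $\tau_k=k\ell+U_k$. From $X_{\tau_k}$ start two further independent walks $Y^k$ and $\widehat Y^k$. We define two paths:
\begin{itemize}
\item $\gamma_k$ runs through the first $S_k$ steps of $\widehat Y^k$ backwards, then follows $X$ from time $\tau_k$ to time $\tau_{k+1}$, and then follows $Y^{k+1}$ until it has $T$ sites;
\item $\chi_k$ follows $X$ from time $k\ell$ to time $\tau_k$, and then follows $Y^k$ until it has $t$ sites.
\end{itemize}
Let $\cF_k$ be generated by $\gamma_j,U_j,S_j$, $j<k$. The path $\chi_k$ is the part of $\gamma_{k-1}$ with $t$ sites which starts at index $S_{k-1}+\ell-U_{k-1}$, so it is $\cF_k$-measurable. Following $X$ up to time $\tau_k$ and then $Y^k$ produces a stationary walk, whatever the value of $U_k$. Hence $(U_k,S_k)$ is independent of $\cF_k$. Given $\cF_k$, $U_k$ and $S_k$, the path $\gamma_k$ is a two-sided walk which is at $\chi_k(U_k)$ at time $S_k$. Lemma \ref{slt} therefore applies with
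\begin{equation}\label{1.6}
g_k(\gamma)=t^{-2}\sum_{0\le i,j<t}1\{\chi_k(i)=\gamma(j)\}.
\end{equation}
Take $n=[uN^d/\ell]+2$. Then $\gamma_0,\dots,\gamma_{n-1}$ cover the trace of $X$ on $[t,t+uN^d]$, which has the required law. We claim that
\begin{equation}\label{1.7}
P[G(\gamma_k)>(u+\e)/T]\le T^C\exp\{-T^{1/20}\},\qquad0\le k<n .
\end{equation}
This suffices. Indeed, by translation invariance, the event in (\ref{1.7}) and the event $\{x\in\gamma_k\}$ occur together with probability at most $TN^{-d}$ times the right-hand side, and $nTN^{-d}\le C$.

Let $\pi$ consist of the first $t$ sites of $\gamma_k$, and let $Z_m=g_m(\gamma_k)$, which depends only on $\chi_m$ and $\pi$. By transience, $\pi$ visits no site more than $T^{1/12}$ times, except with probability $CT\exp\{-cT^{1/12}\}$. Fix such a $\pi$. The sum of the Green function of $\IZ^d$ over $t$ sites is at most $Ct^{2/3}$. So for an independent walk $Y$ with any starting point, $t^{-2}\sum_{i,j<t}1\{Y_i=\pi(j)\}$ has mean at most $Ct^{-2}T^{3/4}\le CT^{-6/5}$. By Khas'minskii's bound it exceeds $b/2$ with probability at most $C\exp\{-cT^{3/40}\}$.

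Each $\chi_m$ consists of a piece of $Y^m$ and a piece of $X$. We read the latter forwards if $m>k$ and backwards if $m\le k$. Given $\pi$, both pieces are simple random walks. Moreover $\chi_m$ can only meet $\pi$ if $X_{m\ell}$ and $X_{(m+1)\ell}$ lie in $B(\pi(0),4T)$. By (\ref{1.4}), the expected number of $m\le n$ with $X_{m\ell}$ in this ball is at most $T^C$. Hence $Z_m\le b$ for all $m<n$, except with probability $T^C\exp\{-cT^{3/40}\}$.

Finally, condition on $\pi$ and on $X$ during $[k\ell,(k+1)\ell]$. For a fixed path $\pi$, the stationary mean of (\ref{1.6}) is $N^{-d}$. We apply Lemma \ref{conc} to $Z_m\wedge b$ for $m>k$, and to the reversed walk for $m<k$. We also have $\xi_kb\le a/T$, except with probability $\exp\{-T^{1/10}\}$. Outside all these exceptional events, $G(\gamma_k)\le nN^{-d}+Ca/T\le(u+Ca)/T$. This proves (\ref{1.7}).
\end{proof}

We close the section with the usual criterion for exponential decay.

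\begin{lemma}\label{decay}
If $k\ge L$ and $|B(0,2k+1)|\,Q^u[0\lr B(0,k)^c]\le\frac12$, then for all $j\ge1$,
\[
Q^u[0\lr B(0,j(2k+1))^c]\le2^{-j}.
\]
\end{lemma}

\begin{proof}
If $0\lr B(0,2k+1+m)^c$, then $0\lr B(0,k)^c$, and some $y$ with $|y|=2k+1$ is connected to $B(y,m)^c$ outside $B(0,2k)$. These two events depend on disjoint families of paths. We sum over $y$ and use induction.
\end{proof}

\section{Extra bonds and sprinkling}

We now add independent bonds to the cloud. They will allow us to merge clusters which come within distance $L$ of each other. In Sections 2 to 5 we fix a level $u$ such that
\begin{equation}\label{2.1}
\e\le u\le u_*+1\quad\mbox{and}\quad\vartheta_T(u)\ge R^{-2d}.
\end{equation}

A {\it bond} is a pair $\{x,y\}$ with $0<|x-y|\le L$. Under $\IP_{v,\kappa}$ the cloud has level $v$, and the bonds are independently open with probability $\kappa$. Two sites are {\it joined} if they form an open bond, or if they are nearest neighbors and both vacant. From now on paths, connections and clusters refer to this relation. The clusters of a set $D$ are defined by paths in $D$, and $\cC_D(x)$ is the one containing $x$. When $\kappa=0$, a cluster with more than one site is a component of the vacant set.

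The model is a function of independent {\it bits}: the absence of each short walk, and the openness of each bond. Connections are increasing in the bits, and the FKG inequality applies. The bit of a bond is {\it attached} to its two endpoints. The bit of a short walk is attached to its sites and their neighbors. Thus a bit is attached to at most $CT$ sites, at mutual distance at most $L$. Whether $x$ and $y$ are joined depends only on bits attached to both.

We work along the line $\IP_s=\IP_{u-s,s}$. The configurations $\omega_s$ are coupled so as to increase with $s$, and we call $s$ the {\it time}.

\begin{proposition}\label{AG}
There is $\sigma=T^{-C}$ with the following property. Let $\cal A$ be an event on a torus of side-length at least $T^2$, which depends only on the partition into clusters and is preserved when clusters merge. Then
\begin{equation}\label{2.2}
\IP_s[{\cal A}]\le Q^{u-\e}[{\cal A}],\qquad0\le s\le10\sigma.
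\end{equation}
\end{proposition}

\begin{proof}
By (\ref{2.1}) and Lemma \ref{decay}, $Q^u[0\lr B(0,L)^c]\ge T^{-C}$. We use the reflection argument of \cite{Ce}. For $1\le k\le L$, some $z$ with $z_1=k$ is connected to $0$ in $B(0,k)$ with probability at least $T^{-C}$. By reflection and the FKG inequality, $0\lr2ke_1$ in $B(0,3k)$ with probability at least $T^{-C}$. The same bound holds for the event that $0$ and $e_1$ are both vacant. For a bond $e=\{x,y\}$, let $F_e$ be the event that a vacant nearest neighbor path connects $x$ and $y$ in $B_e=B(x,CL)$. Treating one coordinate at a time, we get $Q^v[F_e]\ge\tau=T^{-C}$ for all $v\le u$.

Let $0<v\le u$ and $\kappa\le\frac12$, and let ${\cal A}^e$ be the event that $\cal A$ occurs once $e$ is opened. We condition on all bits except those of the short walks which meet $B_e$. Let $p$ and $p'$ be the conditional probabilities of $\cal A$ and ${\cal A}^e$. Since ${\cal A}^e\cap F_e\subseteq\cal A$, the FKG inequality gives $\tau p'\le p$. Hence
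\[
p'-p\le\min(1-p,\,p/\tau)\le2p(1-p)/\tau .
\]
Write $\var_i$ for the variance with respect to the bit $i$. By the Efron--Stein inequality,
\[
\IP_{v,\kappa}[{\cal A}^e\setminus{\cal A}]\le\frac2\tau\sum_{\gamma\cap B_e\ne\emptyset}\IE_{v,\kappa}[\var_\gamma1_{\cal A}].
\]
The walk $\gamma$ is absent with probability $p_\gamma=e^{-v\nu(\gamma)/T}$, and $p_\gamma(1-p_\gamma)\le-v\,\partial_vp_\gamma$. Each $\gamma$ meets at most $T^C$ of the $B_e$. Summing over $e$ and using Russo's formula, we obtain
\[
\partial_\kappa\IP_{v,\kappa}[{\cal A}]\le-T^{C}\,\partial_v\IP_{v,\kappa}[{\cal A}].
\]
So the probability of $\cal A$ does not decrease along the segment from $(u-s,s)$ to $(u-s-sT^C,0)$. It remains to choose $\sigma$ with $10\sigma(1+T^C)\le\e$.
\end{proof}

Under $\IP_s$, the parameter $p_i$ of each bit satisfies $p_i(1-p_i)\le C\,dp_i/ds$. Let $g$ be an increasing function of finitely many bits, which changes by at most $h$ when one bit is changed. The Efron--Stein inequality and Russo's formula give
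\begin{equation}\label{2.3}
\var_s(g)\le\sum_i\IE_s[\var_ig]\le Ch\,\frac d{ds}\IE_s[g].
\end{equation}

The next lemma plays the role of a Markov property.

\begin{lemma}\label{markov}
Let $D$ be finite, let $x_1,x_2\in D$ (possibly equal), and let $K_i=\cC_D(x_i)$ at time $s$. One can construct a copy $\omega'$ of $\omega_s$, and a set $\zeta$ containing each bond independently with probability $\eta$, such that $(K_1,K_2)$, $\omega'$ and $\zeta$ are independent and the following holds for all $D'\subseteq D$.

{\rm i)} Suppose $y\lr K_1\cup K_2$ in $D'$ for $\omega'$. Then there is a set of at most one bond, within distance $L$ of $D'$, whose inclusion in $\zeta$ implies that $y\lr K_1\cup K_2$ in $D$ at time $s+\eta$.

{\rm ii)} Suppose $K_1\lr K_2$ in $D'$ for $\omega'$. Then there is a set of at most two bonds, within distance $L$ of $D'$, whose inclusion in $\zeta$ implies that $K_1\lr K_2$ in $D$ at time $s+\eta$.

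These bonds are determined by $K_1$, $K_2$ and the connecting path.
\end{lemma}

\begin{proof}
The event that $(K_1,K_2)$ takes a given value depends only on the bits attached to the sites of $K_1\cup K_2$. We obtain $\omega'$ from $\omega_s$ by resampling these bits. It is then a copy of $\omega_s$, independent of $(K_1,K_2)$. Given $\omega_s$, the closed bonds open by time $s+\eta$ independently with probability at least $\eta$. So we can choose $\zeta$ independent of $(\omega_s,\omega')$, with all its bonds open at time $s+\eta$.

Let $K_i^+$ be the $L$-neighborhood of $K_i$. Two sites, one of which lies outside $K_1^+\cup K_2^+$, are joined in $\omega'$ if and only if they are joined in $\omega_s$. The same is true if one lies outside $K_1^+$ and the other outside $K_2^+$, because a bit attached to both is then attached to neither $K_1$ nor $K_2$.

For i), follow the path until it enters $K_1^+\cup K_2^+$, and use one bond from there. For ii), keep the part of the path between its last visit to $K_1^+$ and its first visit to $K_2^+$ from then on, and use one bond at each end.
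\end{proof}

\section{A lower bound on connection probabilities}

The aim of this section is Theorem \ref{two}, which bounds connection probabilities from below by a power of $T$ that does not depend on the distance. We start with the one-arm probability, following \cite{DRT}. We use the inequality of \cite{OSSS}: if a randomized algorithm determines a Boolean function $f$ of independent bits, and reads the bit $i$ with probability $\delta_i$, then $\var(f)\le2\sum_i\delta_i\,\IE[\var_if]$.

\begin{lemma}\label{arm}
With $q=\sigma/T^3$, one has $\IP_\sigma[0\lr B(0,\sqrt R)^c]\ge q$.
\end{lemma}

\begin{proof}
Assume the contrary, and let $\phi(s)=\IP_s[0\lr B(0,R)^c]$, so that $\phi\le\frac12$ on $[0,\sigma]$. Choose an integer $k$ uniformly in $[0,R/2]$. Explore the clusters of $B(0,R)$ which meet the shell $\{k\le|y|\le k+L\}$, reading the bits attached to their sites. This determines whether $0\lr B(0,R)^c$.

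A given site is within distance $\sqrt R$ of the shell with probability at most $C/\sqrt R\le q$. Otherwise it is reached with probability at most $q$. So every bit is read with probability at most $CTq$. With (\ref{2.3}) we get $\phi\le CTq\,\phi'$ on $[0,\sigma]$. By (\ref{2.1}), $\phi(\sigma)\ge R^{-2d}e^{cT^2}>1$, a contradiction.
\end{proof}

Let $\cal G$ be the group generated by permutations and sign changes of the coordinates. Pl\"unnecke's inequality, see \cite{Pe}, states that if $K,B\subset\IZ^d$ are finite and non-empty and $|K+B|\le\lambda|K|$, then the $j$-fold sum $B+\dots+B$ has at most $\lambda^j|K|$ elements.

\begin{lemma}\label{sum}
Let $K,\Gamma\subset\IZ^d$ be finite and non-empty. If some coordinate takes at least $k$ values on $\Gamma$, then
\[
\sum_{g\in\cal G}|\Gamma-gK|\ge|K|\,(k^d/|K|)^{1/2d}.
\]
\end{lemma}

\begin{proof}
Let $B=\bigcup_gg\Gamma$. As $B=-B$, the left-hand side is at least $|K+B|$. If $x\in B$, then $2x_je_j\in B+B$ for each $j$, and each coordinate takes at least $k$ values on $B$. So the $2d$-fold sum of $B$ has at least $k^d$ elements. We conclude with Pl\"unnecke's inequality.
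\end{proof}

\begin{proposition}\label{vol}
For $1\le k\le R^{1/3}$, one has $\IE_{3\sigma/2}\big[|\cC_{B(0,k)}(0)|\big]\ge T^{-C}k^d$.
\end{proposition}

\begin{proof}
We may assume $k\ge T^3$. Set $\eta=\sigma/T$ and $p=\eta q/4$, and let $M=T^C$ with a large exponent to be chosen. Suppose that for some $s\ge\sigma$, some integer $r\in[L,k]$ and some $n\ge1$,
\begin{equation}\label{3.1}
\IP_s\big[|\cC_{B(0,r)}(0)|\ge n\big]\ge p .
\end{equation}
Put $r'=9dr$ and $D=B(0,r')$. We will show that one of the following holds:
\begin{align}
&\IP_s\big[|\cC_D(0)|\ge r^d/M\big]\ge p/T,\label{3.2}\\
&\mbox{(\ref{3.1}) holds for $(s+2\eta,r',n')$, with $r'^d/n'\le(r^d/n)^{1-1/8d}$.}\label{3.3}
\end{align}
This implies the proposition. Indeed, start from $(\sigma,[k/T],1)$ and iterate. If $r^d/n\le M$, then (\ref{3.2}) holds. So (\ref{3.2}) occurs after at most $C\log\log R$ steps. At that moment $s\le3\sigma/2$, $r\ge[k/T]$ and $r'\le k$.

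\medskip
Tile $\IZ^d$ by cubes of side-length $8dr$, with an independent uniform shift. Let $\widehat\cC(y)$ be the cluster of $y$ in its cube. The law of this partition is invariant under translations and under $\cal G$. The cube of the origin contains $B(0,r)$ with probability at least $\frac12$. Hence, for some $m\in\{n,2n,4n,\dots\}$,
\[
\IP_s\big[m\le|\widehat\cC(0)|<2m\big]\ge p/T.
\]
If $m\ge r^d/M$, we have (\ref{3.2}). Assume from now on that $m<r^d/M$.

Fix $\Gamma\subseteq B(0,r)$ on which some coordinate takes at least $r/L$ values. Let $g_\Gamma$ be the maximal number of disjoint connected subsets of $D$ which meet $\Gamma$ and have at least $m$ sites. We count the sets $\widehat\cC(y)$ with size in $[m,2m)$ which meet $\Gamma$. Translation invariance and Lemma \ref{sum} give
\[
\IE_s[g_\Gamma]\ge\frac1{2m}\,\IE_s\big[|\Gamma-\widehat\cC(0)|;\ m\le|\widehat\cC(0)|<2m\big]\ge\mu:=T^{-C}(r^d/m)^{1/2d}.
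\]
The exponent here does not depend on $M$. We can therefore choose $M$ so that
\begin{equation}\label{3.4}
\eta\mu/4\ge(r^d/m)^{1/4d}\ge T^2 .
\end{equation}
The function $g_\Gamma$ is increasing, and one bit changes it by at most $T$. By (\ref{2.3}),
\[
\int_s^{s+\eta}\frac{\var_t(g_\Gamma)}{\IE_t[g_\Gamma]^2}\,dt\le\frac{CT}\mu .
\]
So the integrand is at most $C/T$ for some $t$. Chebyshev's inequality and monotonicity yield
\begin{equation}\label{3.5}
\IP_{s+\eta}[g_\Gamma\ge\mu/2]\ge1/2 .
\end{equation}

We apply Lemma \ref{markov} at time $s+\eta$, with $x_1=x_2=0$. By Lemma \ref{arm}, $K_1$ leaves $B(0,r)$ with probability at least $q$, and then $\Gamma=K_1\cap B(0,r)$ is as above. By (\ref{3.5}), with conditional probability at least $\frac12$, there are at least $m\mu/2$ sites connected to $K_1$ in $D$ for $\omega'$. Each of them belongs to $\cC_D(0)$ at time $s+2\eta$ with conditional probability at least $\eta$. Hence, with conditional probability at least $\eta/2$, a fraction at least $\eta/2$ of them do.

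In view of (\ref{3.4}), we obtain (\ref{3.1}) for $(s+2\eta,r',n')$ with $n'=m(r^d/m)^{1/4d}$. Finally $r'^d/n'=(9d)^d(r^d/m)^{1-1/4d}\le(r^d/m)^{1-1/8d}$, and (\ref{3.3}) follows.
\end{proof}

\begin{theorem}\label{two}
There are $\alpha=T^{-C}$ and $c_2$ such that for $|x-y|\le R^{1/3}$,
\begin{equation}\label{3.6}
\IP_{2\sigma}\big[x\lr y\mbox{ in }B(x,c_2(|x-y|+L))\big]\ge\alpha .
\end{equation}
\end{theorem}

\begin{proof}
Let $L\le k\le R^{1/3}$, $D=B(0,5k)$ and $H=\{y\in B(0,4k);\ k\le y_1<k+L\}$. We use Lemma \ref{markov} at time $3\sigma/2$, with $x_1=x_2=0$ and $\eta=\sigma/2$. With probability at least $q/2d$, the cluster $K_1$ contains a path $\Gamma\subseteq B(0,3k)$ from $0$ to $\{y_1>2k\}$.

Fix such a path. Any $K\subseteq B(0,k)$ has at least $|K|/(2k+1)$ sites with a common first coordinate $h$, and $\Gamma$ has a site $z$ with $k+h\le z_1<k+h+L$. Thus $|H\cap(\Gamma-K)|\ge|K|/(2k+1)$. By translation invariance and Proposition \ref{vol},
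\[
\sum_{y\in H}\IP_{3\sigma/2}\big[y\lr\Gamma\mbox{ in }B(y,k)\big]=\IE_{3\sigma/2}\big[|H\cap(\Gamma-\cC_{B(0,k)}(0))|\big]\ge T^{-C}k^{d-1}.
\]
Part i) of Lemma \ref{markov} now gives $\sum_{y\in H}\IP_{2\sigma}[0\lr y\mbox{ in }D]\ge T^{-C}k^{d-1}$. Since $|H|\le CLk^{d-1}$, some term is at least $T^{-C}$. For this $y$, reflection and the FKG inequality show that $0\lr2y_1e_1$ in $B(0,9k)$ with probability at least $T^{-C}$.

Given $0\le j\le R^{1/3}$, take $k=L\vee[j/2]$. Then $2y_1e_1$ is linked to $je_1$ by at most four bonds, each open with probability $2\sigma$. With the FKG inequality this proves (\ref{3.6}) along the axes, and then in general.
\end{proof}

\section{Uniqueness of long clusters}

We now show that long clusters which come close to each other almost always merge after a short time. Sprinkling arguments for uniqueness of this kind go back to \cite{BT}. We then deduce a criterion for supercriticality, and a two-arm estimate when the criterion fails.

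Given integers $r\le\ell$, let $D=B(0,10\ell)$ and $G=r\IZ^d\cap B(0,8\ell)$. A cluster of $D$ at time $s$ is {\it long} if its diameter is at least $\ell$. Given $\eta$, a point $z\in G$ is {\it exceptional} if $B(z,3r)$ meets two long clusters which are not connected in $D$ at time $s+2\eta$.

\begin{proposition}\label{few}
Fix $h>0$ such that $\eta=T^{-h}\le\sigma$. There is an integer $M(\eta)\le T^{C(h)}$ such that, for $2\sigma\le s\le8\sigma$, $r\ge L$ and $M(\eta)\,r\le\ell\le R^{1/3}$, with probability at least $1-e^{-T}$ at most $M(\eta)$ points are exceptional.
\end{proposition}

\begin{proof}
Let $m=\lceil T^3/(\alpha\eta^2)\rceil$ and $\rho=\ell/(Tm)$. We will have $M(\eta)\ge Tm$, so that $\rho\ge L$. A cluster of $D$ at time $s+\eta$ is {\it massive} if it has at least $\alpha\eta|B(0,\rho)|/2$ sites. There are at most $n_0=C(Tm)^d/(\alpha\eta)$ massive clusters.

Let $x\in B(0,9\ell)$, and apply Lemma \ref{markov} at time $s$ with $x_1=x_2=x$. If $K_1$ is long, it contains sites $z_1,\dots,z_m\in B(x,\ell/2)$ at mutual distance at least $\ell/4m$. Consider the sites of $B(z_i,\rho)$ which become connected to $K_1$ through part i) of the lemma, with $D'=B(z_i,\ell/20m)$. By Theorem \ref{two}, their number has conditional mean at least $\alpha\eta|B(0,\rho)|$. So it is at least half that value with probability at least $\alpha\eta/2$. These $m$ events are independent given $K_1$. Hence the probability that $K_1$ is long and not contained in a massive cluster is at most $e^{-T^2}$.

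Next let $x_1,x_2\in D$, and apply Lemma \ref{markov} at time $s+\eta$. Call $z\in G$ a {\it contact} if $B(z,3r)$ meets both $K_1$ and $K_2$. If there are at least $Tm$ contacts, we can select $m$ of them at mutual distance at least $Cr$, with $C$ large compared with $c_2$. By Theorem \ref{two} and part ii) of the lemma, each of these independently connects $K_1$ to $K_2$ with probability at least $\alpha\eta^2$. So the probability that $K_1$ and $K_2$ have $Tm$ contacts and are not connected in $D$ at time $s+2\eta$ is at most $e^{-T^2}$.

We sum over $x,x_1,x_2$. Outside an event of probability $e^{-T}$, every exceptional point is a contact of two massive clusters which have fewer than $Tm$ contacts. We can thus take $M(\eta)=\lceil n_0^2\,Tm\rceil$.
\end{proof}

We define
\begin{equation}\label{4.1}
\Lambda_0=T\,M(\sigma),\qquad\delta_0=\Lambda_0^{-d}/T,\qquad\delta_s(r)=\IP_s\big[B(0,2r)\not\lr B(0,2\Lambda_0r)^c\big].
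\end{equation}
Given $s$ and $r$, let $\ell=\Lambda_0r$. Let $\cU(x)$ be the event that
\begin{itemize}
\item $B(x,2r)\lr B(x,2\ell)^c$ at time $s$, and
\item all paths of time $s$ in $B(x,7\ell)$ with diameter at least $\ell$ lie in one cluster $O_x$ of $B(x,10\ell)$ at time $s+2\sigma$.
\end{itemize}
If $\cU(x)$ and $\cU(x')$ occur and $|x-x'|\le\ell$, then $O_x$ and $O_{x'}$ intersect. Indeed, both contain a path from $B(x,2r)$ stopped when it leaves $B(x,2\ell)$.

\begin{lemma}\label{crit}
For $2\sigma\le s\le8\sigma$, $r\ge L$ and $\ell=\Lambda_0r\le R^{1/3}$,
\[
\IP[\cU(0)^c]\le e^{-T}+C\Lambda_0^d\,\delta_s(r).
\]
\end{lemma}

\begin{proof}
Take $\eta=\sigma$. Outside an event of the stated probability, at most $M(\sigma)$ points are exceptional, and $B(z,2r)\lr B(z,2\ell)^c$ for every $z\in G$. In particular each $B(z,2r)$ meets a long cluster. For non-exceptional $z$, the long clusters which meet $B(z,3r)$ lie in one cluster of $D$ at time $s+2\sigma$. This cluster is the same for non-exceptional neighbors in $G$.

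Call a hyperplane $\{z\in G;\ z_i=jr\}$ {\it free} if it has no exceptional point. In each direction all but at most $M(\sigma)$ hyperplanes are free. So the union of the free hyperplanes is connected, and all its points determine the same cluster $O_0$. A path in $B(0,7\ell)$ of diameter at least $\ell$ comes within distance $r$ of more than $M(\sigma)$ parallel hyperplanes. One of them is free, and hence the path lies in $O_0$.
\end{proof}

We turn to the case where Lemma \ref{crit} is of no use, that is,
\begin{equation}\label{4.2}
\delta_{4\sigma}(r)\ge\delta_0\quad\mbox{for all integers }r\in[L,R^{1/4}].
\end{equation}
Given $r$ and an integer $\Lambda_1\ge\Lambda_0$, we now set $\rho=3\Lambda_0r$ and $\ell=\Lambda_1\rho$. Let $W$ be the set of sites of $B(0,2\rho)\setminus B(0,\rho)$ which are connected to $B(0,20\ell)^c$ outside $B(0,\rho)$. A step of a path is {\it inner} if both its ends lie in $B(0,2r)$. We define the two-arm event
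\begin{equation}\label{4.3}
\begin{split}
H_r=\{&\mbox{some two sites of $W$ are not connected in $B(0,20\ell)$}\\
&\mbox{by a path without inner steps}\}.
\end{split}
\end{equation}

\begin{proposition}\label{twoarm}
Assume {\rm(\ref{4.2})}. One can choose $\Lambda_1\le T^C$ so that, whenever $r\ge L$ and $\ell\le R^{1/4}$,
\begin{equation}\label{4.4}
\int_{2\sigma}^{3\sigma}\IP_s[H_r]\,ds\le\sigma/T .
\end{equation}
\end{proposition}

\begin{proof}
Let $F_s$ be the event that at time $s$ two distinct clusters of $B(0,20\ell)$ meet both $B(0,2\rho)$ and $B(0,19\ell)^c$. Condition on the bits attached to sites outside $B(0,\rho)$. They determine $W$, and $H_r$ is decreasing in the other bits. The event $\{B(0,2r)\not\lr B(0,2\Lambda_0r)^c\}$ is decreasing and independent of the conditioning. When it occurs, no path from $W$ has an inner step, so that $H_r$ implies $F_s$. The FKG inequality yields
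\begin{equation}\label{4.5}
\delta_0\,\IP_s[H_r]\le\IP[F_s].
\end{equation}

Let $F'_s\subseteq F_s$ be the event that two such clusters are connected in $B(0,20\ell)$ at time $s+2\eta$, where $\eta\le\sigma/2$ will be chosen below. We use Proposition \ref{few} with $\rho$ in place of $r$. If the translate of $F_s\setminus F'_s$ by $z\in G$ occurs, then $z$ is exceptional, because $D\subseteq B(z,20\ell)$. As $|G|\ge\Lambda_1^d$, we find for $\Lambda_1\ge M(\eta)$ that
\begin{equation}\label{4.6}
\IP[F_s\setminus F'_s]\le e^{-T}+M(\eta)/\Lambda_1^d .
\end{equation}

It remains to show that mergers are rare. For a cluster $K$ of $B(0,20\ell)$, let $g(K)$ be the maximal number of disjoint paths in $K$ from $B(0,2\rho)$ to $B(0,2\Lambda_0\rho)^c$. The sum $g=\sum_Kg(K)$ is increasing, and one bit changes it by at most $T$. By (\ref{4.2}), $\IP_s[g=0]\ge\delta_0$ for $s\le4\sigma$. So for any integer $k\ge1$ one has $\var_s(g\wedge k)\ge k^2\delta_0\,\IP_s[g\ge k]$, and (\ref{2.3}) gives
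\[
\int_0^{4\sigma}\IP_s[g\ge k]\,ds\le\frac{CT}{\delta_0k}.
\]
The quantity $\Psi=\sum_K(g(K)-1)_+\le g$ is non-decreasing in time. It grows by at least $1$ when two clusters with $g(K)\ge1$ merge. Hence, on $F_s'$, either $g\ge k$ at time $s+2\eta$, or $\Psi\wedge k$ grows by at least $1$ between $s$ and $s+2\eta$. Therefore
\begin{equation}\label{4.7}
\int_{2\sigma}^{3\sigma}\IP[F'_s]\,ds\le\frac{CT}{\delta_0k}+2\eta k .
\end{equation}
We choose first $k=\lceil T^3/(\sigma\delta_0^2)\rceil$, then $\eta=T^{-C}\le\sigma\delta_0/(kT^2)$, and then $\Lambda_1=\lceil M(\eta)T^2/\delta_0\rceil$. The claim follows from (\ref{4.5})--(\ref{4.7}).
\end{proof}

\section{A sharp threshold}

In this section we rule out (\ref{4.2}), and construct the giant component for the cloud.

\begin{theorem}\label{sharp}
One can choose $A=A(d)$ in {\rm(\ref{1.1})} so that, for large $T$ and under {\rm(\ref{2.1})}, there is an integer $r\in[L,R^{1/4}]$ with $\delta_{4\sigma}(r)<\delta_0$.
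\end{theorem}

\begin{proof}
Assume (\ref{4.2}). Let $\Lambda=T\Lambda_0\Lambda_1$, $r_i=L\Lambda^i$ and $J=[c_3\log T]$, with $c_3$ to be chosen. Since $\Lambda\le T^C$, we have $r_J\le R^{1/4}$ if $A$ is large enough in terms of $d$ and $c_3$. The other constants in this proof depend neither on $c_3$ nor on $A$.

We work on the torus of side-length $n=r_J$. Let $f$ be the indicator of the event that some closed path {\it winds}, that is, has a lift to $\IZ^d$ which is not closed. Put $\phi(s)=\IE_s[f]$.

A bounded number of the connections in (\ref{3.6}), placed along an axis, produce a winding path. By the FKG inequality, $\phi(2\sigma)\ge\alpha^C$. On the other hand, let $r=[n/10\Lambda_0]$, and cover the torus by $C\Lambda_0^d$ balls $B(z,2r)$. If none of them is connected to $B(z,2\Lambda_0r)^c$, then $f=0$. Hence $1-\phi(3\sigma)\ge\delta_0^{C\Lambda_0^d}$. Together these bounds give
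\begin{equation}\label{5.1}
\int_{2\sigma}^{3\sigma}\frac{\phi'(s)}{\phi(s)(1-\phi(s))}\,ds\le T^C .
\end{equation}

By Proposition \ref{twoarm}, the times $s\in[2\sigma,3\sigma]$ such that $\IP_s[H_{r_i}]\le\frac14$ for all $i<J$ form a set of measure at least $\sigma/2$. We will show that at such times
\begin{equation}\label{5.2}
\phi'(s)\ge c\,(4/3)^J\,\phi(s)(1-\phi(s)).
\end{equation}
For large $c_3$ this contradicts (\ref{5.1}). We then fix $c_3$, and after it $A$.

\medskip
Let $f=\sum_Sf_S$ be the orthogonal Fourier--Walsh expansion of $f$ under $\IP_s$, indexed by sets of bits, and let $\mu(S)=\IE_s[f_S^2]$. If $\IE_I$ denotes integration over the bits in $I$, then $\IE_If=\sum_{S\cap I=\emptyset}f_S$. We assign each bit to one of the sites it is attached to, in a translation invariant way. A set of sites then also stands for the set of its bits.

Tile the torus by nested cubes of side-lengths $r_0,\dots,r_J$, and call those of side-length $r_i$ the $i$-cubes. Let $N_i(S)$ be the number of $i$-cubes which meet $S$, and let $I_i=\sum_S\mu(S)N_i(S)$. By (\ref{2.3}),
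\begin{equation}\label{5.3}
I_J=\var_s(f),\qquad I_0\le\sum_S\mu(S)|S|=\sum_j\IE_s[\var_jf]\le C\phi'(s).
\end{equation}
So (\ref{5.2}) will follow from $I_{i+1}\le\frac34I_i$.

Let $b$ be an $i$-cube, and $B$ the $(i+1)$-cube containing it. We say that $b$ is {\it lonely} for $S$ if $S$ meets $b$ but not $B\setminus b$. If $N_i'(S)$ is the number of lonely $i$-cubes, then
\begin{equation}\label{5.4}
N_{i+1}(S)\le\tfrac12\big(N_i(S)+N'_i(S)\big).
\end{equation}
With $\Delta_b=f-\IE_bf$, we have
\begin{equation}\label{5.5}
\sum_{S\cap b\ne\emptyset}\mu(S)=\IE_s[\Delta_b^2],\qquad\sum_{S:\ b\ {\rm lonely}}\mu(S)=\IE_s\big[(\IE_{B\setminus b}\Delta_b)^2\big].
\end{equation}
The first quantity does not depend on $b$, by translation invariance.

Pick $z\in b$, and let $\rho,\ell$ be as in (\ref{4.3}) with $r=r_i$, so that $\ell=3r_{i+1}/T$. We say that $b$ is {\it central} if $B(z,21\ell)\subseteq B$. All but a fraction $C/T$ of the $i$-cubes are central. Let $b$ be central, and let $H$ be the translate of $H_{r_i}$ by $z$. The bits of $b$ only affect inner steps. Hence $H$ depends only on the bits of $B\setminus b$.

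We claim that $\Delta_b=0$ outside $H$. Suppose that $H$ fails and that some choice of the bits of $b$ produces a winding path. It suffices to find a winding path without inner steps, for then $f=1$ whatever the bits of $b$ are. If the given path has inner steps, cut it at its visits to $B(z,2r_i)$. One of the pieces lifts to a path between two different copies of this ball. This piece has no inner step, and it leaves $B(z,20\ell)$. It visits the translate of $W$ before its first exit from $B(z,20\ell)$, and again after its last return. Since $H$ fails, these two sites are connected in $B(z,20\ell)$ without inner steps. This closes up a winding path, and proves the claim.

By the Cauchy--Schwarz inequality, $(\IE_{B\setminus b}\Delta_b)^2\le\IP_s[H]\,\IE_{B\setminus b}[\Delta_b^2]$. So for central $b$, the second quantity in (\ref{5.5}) is at most a quarter of the first. Summing over $b$, we get
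\[
\sum_S\mu(S)N_i'(S)\le\Big(\frac14+\frac CT\Big)I_i\le\frac12I_i .
\]
With (\ref{5.4}) this gives $I_{i+1}\le\frac34I_i$, as required.
\end{proof}

\begin{corollary}\label{giant} $(R^2\le N\le e^{\sqrt T}$, under {\rm(\ref{2.1})}$)$

With $Q^{u-\e}$-probability at least $1-C/R$, the vacant set on $E$ has a component which is within distance $R$ of every site and has volume at least
\[
\big(\vartheta_T(u)\vee q-1/R\big)N^d .
\]
\end{corollary}

\begin{proof}
Take $r$ from Theorem \ref{sharp}, $\ell=\Lambda_0r$ and $s=4\sigma$. Call $x\in\ell\,\IZ^2\times\{0\}^{d-2}$ {\it bad} if $\cU(x)$ fails. By Lemma \ref{crit} this has probability at most $C/T$. Points at mutual distance at least $30\ell$ are bad independently.

Let $r'=T^2\ell$. If the rectangle $[0,3\Lambda_0r']\times[0,r']$ is crossed lengthwise by points which are not bad, then $B(0,2r')\lr B(0,2\Lambda_0r')^c$ at time $6\sigma$. Otherwise, by planar duality, the rectangle contains a self-avoiding $\star$-path of $T^2$ bad points. Hence
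\[
\delta_{6\sigma}(r')\le T^C\,8^{T^2}(C/T)^{cT^2}\le e^{-T^2}.
\]

We apply Lemma \ref{crit} again, with $r'$ and $s=6\sigma$. Note that $\Lambda_0r'\le R^{1/3}$. With probability at least $1-2N^de^{-T}$, the corresponding events $\cU(x)$ occur for all $x\in E$. Then all the $O_x$ lie in one cluster at time $8\sigma$. This cluster meets every $B(x,2r')$. It also contains every $x$ such that $x\lr B(x,\sqrt R)^c$ at time $6\sigma$.

By Lemma \ref{arm} and monotonicity, the number of such $x$ has mean at least $(\vartheta_T(u)\vee q)N^d$. Its variance is at most $CR^{d/2}N^d$. We conclude with Chebyshev's inequality and Proposition \ref{AG}.
\end{proof}

\section{Critical window and volume of the giant component}

We first compare different values of $T$, in order to relate $\vartheta_T$ to $\theta$. We then return to the walk. We no longer assume (\ref{2.1}).

\begin{proposition}\label{chain}
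There is $c_4$ such that, with $w=c_4\e$, for large $T$ and $0\le u\le u_*+1$:
\begin{align}
&\vartheta_T(u)\ge R^{-2d}\ \mbox{ if }u\le u_*-w,\qquad\vartheta_T(u)<R^{-2d}\ \mbox{ if }u\ge u_*+w,\label{6.1}\\
&\theta(u+w)-1/R\le\vartheta_T(u)\le\theta(u-w)+C/R,\label{6.2}\\
&\theta(u_*-2w)\ge q/2.\label{6.3}
\end{align}
\end{proposition}

\begin{proof}
Let $\e_j,R_j,\vartheta_j$ correspond to $2^jT$. Choose $c_4$ so that $w/2\ge4\sum_j\e_j$.

Suppose that $\vartheta_0(u)<R_0^{-2d}$. Since $R_1/R_0\ge T^2$, Lemma \ref{decay} gives $Q^u_T[0\lr B(0,R_1)^c]\le2^{-T}$. We use Proposition \ref{couple} for $T$ and then for $2T$, and obtain $\vartheta_1(u+2\e_0)<R_1^{-2d}$. By iteration, $\vartheta_j(u+2\sum_{i<j}\e_i)<R_j^{-2d}$ for all $j$. Proposition \ref{couple} then shows that
\begin{equation}\label{6.4}
\theta(u+w/2)=0 .
\end{equation}

Suppose instead that $\vartheta_0(u)\ge R_0^{-2d}$, and let $y=\vartheta_0(u)\vee q$. We claim that
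\begin{equation}\label{6.5}
\theta(u-w/2)\ge y-C/R\ge q/2 .
\end{equation}
We may assume $u\ge w/2$. Apply Corollary \ref{giant} with $N=R_1^2$, and then Proposition \ref{couple} for $T$ and for $2T$. With $Q_{2T}^{u-3\e_0}$-probability at least $1-C/R_0$, there is a component of volume at least $(y-1/R_0)N^d$. This exceeds $|B(0,R_1)|$, so every site $x$ of the component is connected to $B(x,R_1)^c$. Taking expectations,
\[
\vartheta_1(u-3\e_0)\ge y-C/R_0 .
\]
This is larger than $R_1^{-2d}$, so we can iterate. We get $\vartheta_j(u-3\sum_{i<j}\e_i)\ge y-C\sum_{i<j}1/R_i$ for all $j$. Proposition \ref{couple} yields (\ref{6.5}) as $j\to\infty$.

Now (\ref{6.1}) follows from (\ref{6.4}), (\ref{6.5}) and the definition of $u_*$. The upper bound in (\ref{6.2}) follows from (\ref{6.5}), and the lower bound from Proposition \ref{couple}. For (\ref{6.3}), use (\ref{6.5}) at $u=u_*-w$.
\end{proof}

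\begin{theorem}\label{RI} $(d\ge3)$

For $0\le u<u_*$ one has $\theta(u)\ge c(u_*-u)^C$. Moreover, for $0<x\le\frac12$, $r\ge\exp\{C(\log x)^2\}$ and $0\le u\le u_*$,
\begin{align*}
&\IP[0\lr B(0,r)^c\mbox{ in }\cV^{u_*+x}]\le r^{-d},\\
&\IP[0\lr B(0,r)^c\mbox{ in }\cV^{u+x}]\le\theta(u)+r^{-1/2}.
\end{align*}
\end{theorem}

\begin{proof}
The first claim follows from (\ref{6.3}), since $q\ge T^{-C}$ and $w=c_4T^{-1/50}$. For the others, take the largest $T$ with $R_T\le r$. Then $R\ge r^{3/4}$ and $w+\e\le x$. Apply Proposition \ref{couple} together with (\ref{6.1}) and (\ref{6.2}).
\end{proof}

We come to the main result.

\begin{theorem}\label{main} $(d\ge3,\ 0<\beta<1)$

There is $c_0=c_0(d)>0$ such that, with $w_N=\exp\{-c_0\sqrt{\beta\log N}\}$,
\[
\lim_NP\big[\mbox{{\rm(\ref{0.4})}, {\rm(\ref{0.5})} and {\rm(\ref{0.6})} hold for all }u\ge0\big]=1 .
\]
\end{theorem}

\begin{proof}
Take the largest $T$ with $R_T^2\le N^\beta$. Then $\log T\sim(\beta\log N/2A)^{1/2}$. We set $c_0=(2A)^{-1/2}/100$. For large $N$ we then have
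\[
w+3\e\le w_N,\qquad R\ge N^{\beta/3},\qquad N\le e^{\sqrt T},\qquad N^de^{-1/\e}\le1/R .
\]
In particular the errors in (\ref{1.3}), with $K=E$, are at most $1/R$.

By (\ref{6.1}) and Lemma \ref{decay}, under $Q^{u_*+w}$ there is a component of diameter larger than $R^2$ with probability at most $N^d2^{-cR}$. Proposition \ref{couple} and monotonicity give (\ref{0.4}).

Now let $u\in\e\IZ\cap[0,u_*+1]$. Each of the next two statements holds with probability at least $1-C/R$.

First, if $u+2\e\le u_*-w$, then $V_N^u$ has a component within distance $R$ of every site, with volume at least $(\theta(u+2\e+w)-2/R)N^d$. This follows from Corollary \ref{giant} at level $u+2\e$, together with (\ref{6.1}), (\ref{6.2}) and Proposition \ref{couple}.

Second, at most $(\theta(u-\e-w)+C/R)N^d$ sites $x$ are connected to $B(x,R)^c$ in $V^u_N$. Indeed, under $Q^{u-\e}$ their number has mean $\vartheta_T(u-\e)N^d$ and variance at most $CR^dN^d$. We use Chebyshev's inequality, (\ref{6.2}) and Proposition \ref{couple}.

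There are at most $C/\e$ such levels, and $\e R\to\infty$. So with probability tending to $1$ both statements hold at all of them. As $V^u_N$ decreases with $u$, we obtain (\ref{0.5}), and (\ref{0.6}) for $u\le u_*+1$. For larger $u$, (\ref{0.6}) follows from (\ref{0.4}).
\end{proof}

\begin{theorem}\label{poly} $(d\ge3)$

There is $c_1>0$ such that {\rm(\ref{0.7})} holds uniformly in $0\le u\le u_*-N^{-c_1}$.
\end{theorem}

\begin{proof}
Let $x=u_*-u$ and $\beta=\frac12$. If $x\ge2w_N$, the claim follows from Theorems \ref{main} and \ref{RI}, because $N^{-1/8}$ is smaller than any power of $w_N$ for large $N$.

Suppose that $N^{-c_1}\le x\le2w_N$. Take $T=[x^{-C}]$, with $C$ so large that $R^{1/3}\ge N$ and $w+2\e\le x$. By (\ref{6.1}), the level $u+2\e$ satisfies (\ref{2.1}). By Proposition \ref{vol} there is $p=T^{-C}$ such that, for all $k\le N$,
\[
\IP_{3\sigma/2}\big[|\cC_{B(0,k)}(0)|\ge pk^d\big]\ge p .
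\]
Let $k=[pN/T]$. If $c_1$ is small, then $k\ge T^2$ and $pk^d\ge2$. The torus contains at least $T/p$ balls of radius $k$ at mutual distance larger than $L$, and these behave independently. So with probability at least $1-e^{-T}$ there is a cluster with at least $pk^d\ge x^CN^d$ sites. Propositions \ref{AG} and \ref{couple} transfer this to $V_N^u$, with an error $N^de^{-1/\e}$ which tends to $0$.
\end{proof}

\begin{remark}\label{rem}\rm
The length $R$ has to be larger than a power of $T$ only because of the proof of Theorem \ref{sharp}. It uses $C\log T$ annuli, each of aspect ratio $T^C$. A polynomial window in Theorem \ref{main} would require, along these lines, a two-arm probability bounded away from $1$ at an aspect ratio independent of $T$. We do not have such a bound.

Inside the window, (\ref{0.6}) bounds the density of large components by $\theta(u-w_N)+o(1)$. This does not decide whether a giant component is present at $u=u_*$. \hfill$\square$
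\end{remark}

\end{document}
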